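\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\leaf}{\mathcal{L}}
\newcommand{\ep}{\epsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}

\title[Secondary geometric control]{Secondary geometric control and
observability of Schr\"odinger waves in integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for a continuous weight to
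observe the Schr\"odinger equation in a prescribed time, on any closed
manifold whose Laplacian is a function of global action operators and on
any product of such manifolds. No convexity or nondegeneracy is assumed.
The weight must meet certain slowly drifting invariant tori, which are
determined by the lattices isotropic for the Hessian of the Hamiltonian.

We apply the criterion to integrable surfaces with unstable orbits, such
as the triaxial ellipsoid, and to products. On a Berger sphere times a
circle, whether observability passes from the factors to the product
depends on the arithmetic of the metric. It can fail even though both
factors satisfy the geometric control condition.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Observability and secondary rays}
An observability estimate expresses the fact that no wave can avoid a
given region for long. Let $X$ be a closed Riemannian manifold with
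Laplacian $\Delta\geq0$, and let $a\geq0$ be a continuous function on
$X$. We say that $a$ \emph{observes in time $T$} if
\begin{equation}\label{obs}
\|u\|^2\leq C\int_0^T\!\!\int_X a\,|e^{-it\Delta}u|^2\,dx\,dt
\quad\text{for all }u\in L^2(X).
\end{equation}
By duality, this is equivalent to exact controllability by sources
$a^{1/2}f$ with $f\in L^2$. Lebeau \cite{Lebeau} showed that \eqref{obs}
holds for all $T>0$ under the \emph{geometric control condition}: every
geodesic meets $\{a>0\}$. On a Zoll manifold this condition is also
necessary \cite{Macia}. On a flat torus, at the other extreme, every
nonzero weight observes \cite{Jaffard,Komornik,AM}.

The sphere and the torus both have integrable geodesic flow, so one is
led to ask for the correct condition in a general integrable system. The
closest earlier work is that of Anantharaman, Fermanian-Kammerer and
Maci\`a \cite{AFM}. They prove semiclassical observability estimates in
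action-angle coordinates when the Hessian of the Hamiltonian is definite.
They also show that isoenergetic nondegeneracy may replace definiteness
in two degrees of freedom, and that in three it no longer prevents
concentration on subtori. See \cite{Wunsch} for related results on
quasimodes and \cite{ALM} for the disk. To our knowledge, no necessary
and sufficient condition has been available for a general Hessian.

In Sections~\ref{sec:actions}--\ref{sec:main} we obtain such a condition
when $\Delta=F(I)$ for commuting action operators $I=(I_1,\dots,I_r)$
with integer spectrum. A commuting remainder of order zero is allowed,
as are products of such manifolds. The actions generate a torus action
on phase space, whose orbits may be singular or of less than maximal
dimension. On an orbit, let $\varpi$ be the frequency vector and $\Omega$
the Hessian of the Hamiltonian in the action variables. The relevant
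objects are the lattices $\Lambda$ of characters of the orbit such that
\begin{equation}\label{null}
\varpi\cdot v=0,\qquad \Omega(v,v')=0\qquad\text{for all }v,v'\in\Lambda.
\end{equation}
Along such a lattice the eigenvalues are asymptotically linear. A wave
concentrated on a common level set of these characters therefore does not
disperse. It drifts at a bounded speed, and we call the moving level set
a \emph{secondary ray}. Theorem~\ref{thm:main} states that $a$ observes
in time $T$ if and only if every secondary ray meets $\{a>0\}$ within
that time. On a Zoll manifold the smallest secondary rays are the closed
geodesics, and on a flat torus every secondary ray projects onto the
whole manifold.

The proof passes from a failure of \eqref{obs} to a model equation on a
torus, using a localization argument of Lindner and Seidel \cite{LS}. In
the model we propagate smallness along the vector fields
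$\sum\Omega_{jk}v_j\partial_{\theta_k}$. These are the fields that Vasy
and Wunsch \cite[Theorem~5.1]{VW} found to propagate second microlocal
regularity on an invariant torus. Condition \eqref{null} describes what
this propagation cannot reach.

\subsection{An application to surfaces and to products}
On an ellipsoid of revolution other than the sphere, the criterion says
that $a$ observes exactly when it is positive somewhere on the equator.
Surfaces with hyperbolic closed geodesics are outside the global
framework, but we treat them one leaf at a time in
Theorem~\ref{thm:surfaces}. This covers the triaxial ellipsoid, generic
Liouville tori and generic surfaces of revolution.

Humbert, Privat and Tr\'elat \cite{HPT} obtained observability on
products under a spectral gap assumption. We consider whether a product
of observing weights observes. The answer is yes for arbitrary products
of Zoll manifolds, flat tori and prolate spheroids. It is no in general:
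we exhibit a Berger sphere for which it is yes with a circle of radius
$1$ and no with a circle of radius $\sqrt3$.

\section{The Quantum Actions}\label{sec:actions}

We call a closed connected Riemannian manifold \emph{globally
integrable}\footnote{The term is borrowed from Bambusi and Langella
\cite{BL}, who use a closely related notion.} if it carries commuting
self-adjoint classical pseudodifferential operators $I_1,\dots,I_r$ of
order one, with spectra in $\ZZ$ and with $\sum I_j^2$ elliptic, such
that
$$\Delta=F(I)+W.$$
Here $F$ is a real classical symbol of order two on $\RR^r$, and $W$ is a
classical operator of order zero commuting with $I$. Flat tori are
examples. So are manifolds whose geodesics are all closed and of the
same length, with $r=1$ and $F$ quadratic \cite{Weinstein,CdV1}; these
are what we mean by Zoll manifolds. So are spheres of revolution with a
single, nondegenerate, critical parallel, with $r=2$ and $W=0$
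\cite{CdV2}.

Let $X=X_1\times\dots\times X_m$ be a product of globally integrable
manifolds. From now on $I=(I^1,\dots,I^m)$ is the list of all the
actions, grouped by factor, and $r$ is their number. The symbols $F$ and
$W$ denote the sums over the factors. Let $\iota=(\iota^1,\dots,\iota^m)$
be the principal symbol of $I$. We identify $S^*X_i$ with
$\{|\iota^i|=1\}$, set
$$Z=S^*X_1\times\dots\times S^*X_m,$$
and regard $a$ as a function on $Z$. With $F_2$ the sum of the principal
parts, put $\varpi_\rho=F_2'(\iota(\rho))$ and
$\Omega_\rho=F_2''(\iota(\rho))$ for $\rho\in Z$.

The Hamilton flows of $\iota$ give an action $\Phi$ of
$\TT^r=(\RR/2\pi\ZZ)^r$ on $Z$. Let $\Gamma_\rho\subset\ZZ^r$ be the
group of characters trivial on the stabilizer of $\rho$. For a subgroup
$\Lambda\subset\ZZ^r$, let $\Lambda^\perp\subset\TT^r$ be its
annihilator. All Haar measures have mass one.

The joint eigenspaces $E_k$ of $I$, for $k\in\ZZ^r$, are finite
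dimensional. We write $k\to\infty$ to mean $\min_i|k^i|\to\infty$, and
$\Pi_N$ for the projection onto the sum of the $E_k$ with
$\min_i|k^i|\geq N$. Let $\A$ be the $C^*$-algebra on $L^2(X)$ generated
by the classical operators of order zero on the individual factors. It
is separable and contains $C(X)$. It has the following properties.

\renewcommand{\theenumi}{\roman{enumi}}
\begin{enumerate}
\item\label{symbol} The principal symbol extends to a surjective
$*$-homomorphism $\sigma:\A\to C(Z)$. If $\sigma(B)=0$ then
$\|B\Pi_N\|\to0$ as $N\to\infty$.

Hence a bounded sequence with $u_j=\Pi_{N_j}u_j$ and $N_j\to\infty$ has a
subsequence with a \emph{defect measure} $\mu$, meaning that
$\ang{Bu_j,u_j}\to\int\sigma(B)\,d\mu$ for all $B\in\A$. A
\emph{$\rho$-sequence} is a sequence of unit vectors $e_j\in E_{k_j}$,
with $k_j\to\infty$, whose defect measure is the invariant probability
measure on the orbit of $\rho$.

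\item\label{egorov} For $B\in\A$, the operator
$B(\theta)=e^{i\theta\cdot I}Be^{-i\theta\cdot I}$ lies in $\A$, is norm
continuous in $\theta$, and has symbol $\sigma(B)\circ\Phi_\theta$. Every
$s\in C(Z)$ with $s\circ\Phi_\theta=e^{iv\cdot\theta}s$ is the symbol of
an element of $\A$ mapping each $E_k$ to $E_{k+v}$. For
$v\in\Gamma_\rho$ there is such an element $S_v$ with
$\sigma(S_v)(\Phi_\theta\rho)=e^{iv\cdot\theta}$.

\item\label{support} If unit vectors in $E_{k_j}$, $k_j\to\infty$, have
defect measure $\mu$ and $\rho\in\supp\mu$, then there is a
$\rho$-sequence whose quantum numbers are a subsequence of the $k_j$.

\item\label{exist} For every $\rho\in Z$ there is a $\rho$-sequence with
$k_j=j\iota(\rho)+O(1)$.

\item\label{taylor} Along any $\rho$-sequence we have
$k_j^i/|k_j^i|\to\iota^i(\rho)$, and for each $v\in\ZZ^r$,
$$F(k_j+v)-F(k_j)=F'(k_j)\cdot v+\tfrac12\Omega_\rho(v,v)+o(1).$$
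\end{enumerate}

\begin{proof}[Verification]
\eqref{symbol} For one factor, $\sigma$ is onto and its kernel consists
of the compact operators. In general $\sigma$ is the tensor product of
these maps. Consider the closed ideal generated by the compact operators
on single factors. The quotient of $\A$ by it is generated by commuting
images of the $C(S^*X_i)$, so it is a quotient of $C(Z)$. This ideal is
therefore $\ker\sigma$, and its elements have the stated property.

\eqref{egorov} For pseudodifferential $B$, use Egorov's theorem and the
boundedness of $[I_j,B]$; the general case follows by density. If
$\sigma(B)=s$, then $\int e^{-iv\cdot\theta}B(\theta)\,d\theta$ is the
required element. For $S_v$, take $\sigma(B)$ to be any continuous
extension of the function $\Phi_\theta\rho\mapsto e^{iv\cdot\theta}$.

\eqref{support} Defect measures of joint eigenfunctions are invariant, by
\eqref{egorov}. Apply operators commuting with $I$ whose symbols equal
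$1$ on the orbit and are supported in shrinking neighborhoods of it.
Then normalize and take a diagonal sequence.

\eqref{exist} By taking tensor products we may assume $m=1$. The orbit
of $\rho$ is an isotropic submanifold of $T^*X$, so it is
$\{x''=0,\ \xi=0\}$ in local symplectic coordinates
$(x',x'',\xi',\xi'')$. Each component of $\iota-\iota(\rho)$ vanishes on
the orbit and has Hamilton field tangent to it. It therefore has the
form $\sum c_l\xi'_l+O(|x''|^2+|\xi''|^2)$ with smooth $c_l$. Normalize
$\psi(x')e^{-|x''|^2/2h}$, where $\psi\in C_c^\infty$ has small support,
and transfer it to $X$ by a microlocally unitary semiclassical Fourier
integral operator \cite[Chapter~11]{Zworski}. This gives unit vectors
$u_h$, with defect measure on the orbit, such that
$$\|(I-h^{-1}\iota(\rho))u_h\|=O(1).$$
So $u_h$ has a component of norm bounded below in some $E_k$ with
$k=h^{-1}\iota(\rho)+O(1)$. If $B$ commutes with $I$ and $\sigma(B)$
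vanishes on the orbit, then $Bu_h\to0$, and the same holds for this
component. Normalize it and take $h=1/j$.

\eqref{taylor} Test with $I^i(1+|I^i|^2)^{-1/2}$, and use Taylor's
formula in each factor.
\end{proof}

\begin{definition}\label{def:ray}
Let $\Lambda\subset\Gamma_\rho$ be a subgroup and let $\beta\in\RR^r$.
Suppose that along some $\rho$-sequence
$$F(k_j+v)-F(k_j)\to\beta\cdot v\quad\text{for all }v\in\Lambda.$$
Then the family of sets
$\mathcal T(t)=\{\Phi_{t\beta+\vartheta}\rho:\ \vartheta\in\Lambda^\perp\}$
is a \emph{secondary ray}.
\end{definition}

\begin{remark}\label{rem:ray}
By \eqref{exist}, every orbit of $\Phi$ is a stationary secondary ray,
with $\Lambda=0$. By \eqref{taylor}, the lattice of any secondary ray is
isotropic for $\Omega_\rho$.
\end{remark}

\section{The Model Equation and the Construction of Profiles}\label{sec:model}

Fix $a$ and $T$, and let
$G=\int_0^Te^{it\Delta}ae^{-it\Delta}\,dt$, so that \eqref{obs} says
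$G\geq1/C$. We shall repeatedly localize almost minimizers of such
operators. Given commuting self-adjoint operators $K=(K_1,\dots,K_d)$
with a joint eigenbasis, let $\spec u\subset\RR^d$ be the set of joint
eigenvalues occurring in $u$.

\begin{lemma}\label{lem:loc}
Let $B\geq0$ be bounded, with $z\mapsto e^{-iz\cdot K}Be^{iz\cdot K}$
norm continuous, and let $\ep>0$. For every unit vector $u$ there is a
unit vector $u'$ with
$$\spec u'\subset\spec u,\qquad \operatorname{diam}\spec u'\leq R,\qquad
\ang{Bu',u'}\leq\ang{Bu,u}+\ep.$$
Here $R$ depends only on $\ep$, $d$, and bounds for $\|B\|$ and the
modulus of continuity.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\RR^d)$ have $L^2$ norm one, and set
$u_\zeta=\chi(K-\zeta)u$. Then $\int\|u_\zeta\|^2d\zeta=1$, and by
Plancherel's theorem
$$\int\ang{Bu_\zeta,u_\zeta}\,d\zeta
=(2\pi)^{-d}\int|\hat\chi(z)|^2\ang{Be^{iz\cdot K}u,e^{iz\cdot K}u}\,dz.$$
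After a sufficiently large dilation of $\chi$, the right side is at most
$\ang{Bu,u}+\ep$. Normalize a suitable $u_\zeta$.
\end{proof}

A wave on a product may have high frequency in only some of the factors.
For $J\subset\{1,\dots,m\}$, write $X=Y\times X_J$, where $X_J$ is the
product of the factors indexed by $J$. An empty product is a point.
\emph{In this section and the next, the notation of
Section~\ref{sec:actions} refers to $X_J$}, and $I_Y$ denotes the actions
of $Y$. If $J=\emptyset$ then $\Pi_N$ is the identity.

Let $G'$ be defined like $G$, with $\Delta$ replaced by
$H=\Delta_Y+F(I)$. Approximate $a$ uniformly by sums of products of
functions on $Y$ and on $X_J$. Since $e^{itW}\in\A$, property
\eqref{symbol} gives $\|(e^{itW}ae^{-itW}-a)\Pi_N\|\to0$ for each $t$.
Therefore
\begin{equation}\label{GG}
\|(G-G')\Pi_N\|\to0\quad\text{as }N\to\infty.
\end{equation}

\begin{definition}
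A \emph{profile} is a triple $(\rho,\Lambda,q)$, with
$\Lambda\subset\Gamma_\rho$ a subgroup and $q:\Lambda\to\RR$, such that
$F(k_j+v)-F(k_j)\to q(v)$ on $\Lambda$ along some $\rho$-sequence. For
$f\in L^2(Y\times\TT^r)$ with $\theta$-frequencies in $\Lambda$, set
$$w_f(t)=e^{-it(\Delta_Y+q(D_\theta))}f,\qquad
g(f)=\int_0^T\!\!\int_Y\int_{\TT^r}a(y,\Phi_\theta\rho)\,|w_f|^2\,d\theta\,dy\,dt.$$
The profile is \emph{dark} if $\inf_{\|f\|=1}g(f)=0$.
\end{definition}

By \eqref{taylor}, the limit exists on $\Lambda$ as soon as it exists on
a generating set, and
\begin{equation}\label{q}
q(v)=\beta\cdot v+\tfrac12\Omega_\rho(v,v)\quad\text{for some }\beta\in\RR^r.
\end{equation}
Model equations of this kind also govern the two-microlocal measures of
\cite{AFM}. We first check that they are realized by waves on $X$.

\begin{lemma}\label{lem:real}
Let $f=\sum f_v(y)e^{iv\cdot\theta}$ be a finite sum over $\Lambda$. Let
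$e_j$ be the $\rho$-sequence of the profile, and put
$u_j=\sum f_v\otimes S_ve_j$. Then $\|u_j\|\to\|f\|$ and
$\ang{Gu_j,u_j}\to g(f)$.
\end{lemma}

\begin{proof}
By \eqref{GG} we may use $G'$. Uniformly on $[0,T]$,
$$e^{itF(k_j)}e^{-itH}u_j
=\sum_v e^{-it(\Delta_Y+q(v))}f_v\otimes S_ve_j+o(1).$$
It remains to use, for $B\in\A$, the limit
\[\ang{BS_ve_j,S_{v'}e_j}\to
\int\sigma(B)(\Phi_\theta\rho)\,e^{i(v-v')\cdot\theta}\,d\theta.\qedhere\]
\end{proof}

\emph{Assume until the end of Section~\ref{sec:prop} that \eqref{obs}
fails.} Call $J$ \emph{unobserved} if, for every $N$, the infimum of
$\ang{Gu,u}$ over unit vectors $u=\Pi_Nu$ is zero. The empty set is
unobserved. We fix a maximal unobserved set $J$.

\begin{lemma}\label{lem:Y}
There are $c,N_0>0$ such that $\ang{Gu,u}\geq c\|u\|^2$ whenever
$u=\Pi_{N_0}u$ and $|I_Y|\geq N_0$ on the spectrum of $u$. Likewise, for
every profile, $g(f)\geq c\|f\|^2$ whenever $|I_Y|\geq N_0$ on the
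spectrum of $f$.
\end{lemma}

\begin{proof}
Otherwise there are unit vectors $u_n=\Pi_nu_n$ with $|I_Y|\geq n$ on
their spectra and $\ang{Gu_n,u_n}\to0$. Apply Lemma~\ref{lem:loc} with
$K=(I_Y,I)$. For some $i\notin J$ we then have $|I^i|\geq n/m-R$ on the
whole spectrum of $u_n'$. Letting $n\to\infty$ and then $\ep\to0$, we
find that some $J\cup\{i\}$ is unobserved, contrary to maximality. The
second assertion follows from the first and Lemma~\ref{lem:real}.
\end{proof}

\begin{lemma}\label{lem:extract}
For every $\ep>0$ there are a profile and a unit vector $f$ with
$g(f)\leq\ep$.
\end{lemma}

\begin{proof}
We may assume $\ep<c$. By \eqref{GG} and Lemma~\ref{lem:loc}, with
$K=(I_Y,I,H)$, there are unit vectors $u_n=\Pi_nu_n$ with spectra of
bounded diameter and $\limsup\ang{G'u_n,u_n}\leq\ep$. By
Lemma~\ref{lem:Y}, $I_Y$ is bounded on these spectra, and hence so is
$\Delta_Y$. Choose $k_n$ in the $I$-spectrum of $u_n$. Along a
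subsequence,
$$u_n=\sum_{\alpha=(l,v)}\varphi_l\otimes u_{n,\alpha},\qquad
u_{n,\alpha}\in E_{k_n+v},\qquad F(k_n+v)-F(k_n)\to q_v.$$
Here $\alpha$ runs over a fixed finite set, and the $\varphi_l$ are
orthonormal with $\Delta_Y\varphi_l=\lambda_l\varphi_l$. By
\eqref{symbol} we may also assume that
$$\ang{Bu_{n,\alpha},u_{n,\alpha'}}\to\int_Z\sigma(B)M_{\alpha\alpha'}\,d\mu
\qquad(B\in\A),$$
where $\mu$ is a probability measure and $M(\rho)$ is a nonnegative
matrix of trace one.

The left side is unchanged if $B$ is replaced by
$\int e^{i(v-v')\cdot\theta}B(\theta)\,d\theta$. Put
$w_\alpha=\varphi_l(y)e^{iv\cdot\theta-it(\lambda_l+q_v)}$ and
$$\gamma_{\alpha\alpha'}(\rho)=\int_0^T\!\!\int_Y\int_{\TT^r}
a(y,\Phi_\theta\rho)\,w_\alpha\overline{w_{\alpha'}}\,d\theta\,dy\,dt.$$
Then
$$\int_Z\sum_{\alpha,\alpha'}M_{\alpha\alpha'}\gamma_{\alpha\alpha'}\,d\mu
=\lim\ang{G'u_n,u_n}\leq\ep.$$
For $\mu$-almost every $\rho$, the inequality $M_{\alpha\alpha}(\rho)>0$
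implies $\rho\in\supp(M_{\alpha\alpha}\mu)$. Choose such a $\rho$ at
which the integrand is at most $\ep$. Diagonalizing $M(\rho)$ gives a
unit vector $(\xi_\alpha)$ with
$$\sum\xi_\alpha\overline{\xi_{\alpha'}}\,\gamma_{\alpha\alpha'}(\rho)\leq\ep,$$
and with $\xi_\alpha=0$ whenever $M_{\alpha\alpha}(\rho)=0$.

Since $\gamma_{\alpha\alpha'}(\rho)=0$ unless $v-v'\in\Gamma_\rho$, we
may take $\xi$ to involve only one coset of $\Gamma_\rho$. After
translating $k_n$, we may assume $\xi_{(l,0)}\neq0$ for some $l$. Let
$\Lambda$ be generated by the $v$ occurring in $\xi$. Property
\eqref{support}, applied to $u_{n,(l,0)}$ normalized, gives a
$\rho$-sequence along a subsequence of the $k_n$. This defines a
profile, and $f=\sum\xi_\alpha\varphi_le^{iv\cdot\theta}$ has
$g(f)\leq\ep$.
\end{proof}

The next lemma shows that the infimum over all profiles is attained. The
nested localization in its proof is the device of Lindner and Seidel
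\cite{LS}.

\begin{lemma}\label{lem:compact}
Let $(\rho_n,\Lambda_n,q_n)$ be profiles, and let $f_n$ be unit vectors
with $g_n(f_n)\to0$. Then there is a dark profile $(\rho,\Lambda,q)$
with the following property. Along a subsequence there are points
$(k_n',v_n)$ in the $(I_Y,D_\theta)$-spectrum of $f_n$, with $k_n'$
bounded, such that each $v\in\Lambda$ lies in $\Lambda_n$ for large $n$
and
\begin{equation}\label{diff}
q_n(v_n+v)-q_n(v_n)\to q(v).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\rho_n\to\rho$. Let $\tilde g_n$ be $g_n$ with the weight
$a(y,\Phi_\theta\rho_n)$ replaced by $a(y,\Phi_\theta\rho)$. The
difference of the two forms tends to zero in norm. Distinct cosets of
$\Gamma_\rho$ are orthogonal for $\tilde g_n$. So we may assume that the
$\theta$-frequencies of $f_n$ lie in one coset, and that
$\tilde g_n(f_n)\leq2^{-n}$.

Apply Lemma~\ref{lem:loc} to $\tilde g_n$, with
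$K=(I_Y,D_\theta,\Delta_Y+q_n(D_\theta))$, successively for
$\ep=2^{-n},2^{-n+1},\dots,2^{-1}$. The modulus of continuity does not
depend on $n$. We obtain unit vectors $f_n^\ell$, $1\leq\ell\leq n$,
such that
$$\spec f_n^1\subset\dots\subset\spec f_n^n\subset\spec f_n,\quad
\operatorname{diam}\spec f_n^\ell\leq R_\ell,\quad
\tilde g_n(f_n^\ell)\leq2^{1-\ell}.$$
Take $(k_n',v_n)$ from a point of $\spec f_n^1$. Applying
Lemma~\ref{lem:Y} to $f_n^\ell$, for a fixed $\ell$ with $2^{1-\ell}<c$,
shows that $k_n'$ is bounded.

For each $\ell$, the vectors $e^{-iv_n\cdot\theta}f_n^\ell$ now lie in a
fixed finite dimensional space. Pass to a diagonal subsequence along
which they converge to a unit vector $f^\ell$, their set $\Sigma_\ell$ of
$\theta$-frequencies is eventually constant, and the left side of
\eqref{diff} converges on $\Sigma_\ell$. Let
$\Lambda\subset\Gamma_\rho$ be generated by all the $\Sigma_\ell$. By
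\eqref{q}, the left side of \eqref{diff} is
$\frac12\Omega_{\rho_n}(v,v)$ plus an additive function of $v$, so it
converges on all of $\Lambda$. Call the limit $q$.

If $(e_{n,j})_j$ defines the $n$th profile, then $S_{v_n}e_{n,j}$,
normalized, is again a $\rho_n$-sequence. Choosing $j=j(n)$ large enough
gives a $\rho$-sequence which shows that $(\rho,\Lambda,q)$ is a profile.
It is dark because $g(f^\ell)\leq2^{1-\ell}$.
\end{proof}

\section{Propagation along the Hessian}\label{sec:prop}

By Lemmas~\ref{lem:extract} and~\ref{lem:compact}, dark profiles exist.
We now remove their dispersive directions.

\begin{proposition}\label{prop:hess}
Let $(\rho,\Lambda,q)$ be a dark profile with $\Lambda$ of least rank.
Let $\beta$ be as in \eqref{q}, and let
$$\Lambda_0=\{v\in\Lambda:\ \Omega_\rho(v,v')=0\text{ for all }v'\in\Lambda\}.$$
Then there is $\theta_0\in\TT^r$ such that
$$a(y,\Phi_{\theta_0+t\beta+\vartheta}\rho)=0\quad\text{for all }
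y\in Y,\ t\in[0,T],\ \vartheta\in\Lambda_0^\perp.$$
\end{proposition}

\begin{proof}
Write $\Omega=\Omega_\rho$. Let $V\subset\RR^r$ be the span of
$\Omega\Lambda$ and $\pi_V$ the orthogonal projection onto it. Then
$\Lambda_0=\Lambda\cap V^\perp$, and on the span of $\Lambda$ the form
$\Omega(v,v)$ is a quadratic function of $\pi_Vv$. Consider the
commuting operators
$$P=\big(-\Delta_Y-\tfrac12\Omega(D_\theta,D_\theta),\ \pi_VD_\theta\big)$$
and the group $\tau_s=e^{is\cdot P}$, where $s=(s_0,s')\in\RR\times V$.
It acts on waves by translation:
$$w_{\tau_sf}(t,y,\theta)=w_f(t+s_0,\,y,\,\theta+s_0\beta+s').$$
Let $g_\delta$ be $g$ with $a$ replaced by $(a-\delta)_+$ and $[0,T]$ by
$[\delta,T-\delta]$. By uniform continuity there is $\ep(\delta)>0$ such
that
\begin{equation}\label{slack}
0\leq g(f)-g_\delta(f)\leq C\delta\|f\|^2,\qquad
g_\delta(\tau_sf)\leq g(f)\ \text{ for }|s|\leq\ep(\delta).
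\end{equation}
Note that $g^{1/2}$ and $g_\delta^{1/2}$ are bounded seminorms.

We first claim that $g$ is bounded below on the spectral subspace
$\{|P|>N\}$ for some $N\geq1$. If not, there are unit vectors $f_n$ with
$|P|>n$ on their spectra and $g(f_n)\to0$. Lemma~\ref{lem:compact} gives
a dark profile with lattice $\Lambda'\subset\Lambda$. Since $k_n'$ is
bounded, $|\pi_Vv_n|\to\infty$. By \eqref{q} and \eqref{diff},
$\Omega(v_n,v)$ converges for every $v\in\Lambda'$. So $\Lambda'$ cannot
have the same span as $\Lambda$, and this contradicts minimality. The
claim and \eqref{slack} give, for all small $\delta$,
\begin{equation}\label{coercive}
\|f\|\leq C_1\|1_{|P|\leq N}f\|+C_1g_\delta(f)^{1/2}.
\end{equation}

Next we construct almost minimizers on which $P$ is bounded. Take unit
vectors $f_n$ with $g(f_n)\to0$, whose spectral measures for $P$ converge
vaguely to a measure $\nu$ on $\RR\times V$. Let $\psi$ be an even smooth
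probability density supported in the unit ball of $\RR\times V$. For
integers $p\geq0$ and $\ep\leq\ep(\delta)$, the operator
$|P|^{2p}\hat\psi(\ep P)$ is an integral of the $\tau_s$ against a smooth
function supported in $|s|\leq\ep$. By \eqref{slack},
\begin{equation}\label{iterated}
g_\delta\big(|P|^{2p}\hat\psi(\ep P)f_n\big)\to0.
\end{equation}
Inserting these vectors in \eqref{coercive}, we get
$$\int|\eta|^{4p}|\hat\psi(\ep\eta)|^2\,d\nu(\eta)\leq C_1^2N^{4p}.$$
Letting $\ep\to0$ and then $p\to\infty$ shows that $\nu$ is supported in
$|\eta|\leq N$. Set $h_n=1_{|P|\leq N+1}f_n$. By \eqref{coercive},
$\liminf\|h_n\|>0$. Moreover
$$\lim_n\|h_n-\hat\psi(\ep P)f_n\|^2=\int|1-\hat\psi(\ep\eta)|^2\,d\nu,$$
which tends to zero with $\ep$. With \eqref{iterated} for $p=0$, this
gives $g_\delta(h_n)\to0$ for each small $\delta$. Hence $g(h_n)\to0$.

We now propagate. The functions $s\mapsto g_\delta(\tau_sh_n)$ extend to
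entire functions bounded by $Ce^{2(N+1)|\operatorname{Im}s|}$, uniformly
in $n$. By \eqref{slack} they tend to zero for small real $s$. By
Montel's theorem and the identity theorem, they tend to zero for all $s$.
Letting $\delta\to0$, we obtain
\begin{equation}\label{alls}
g(\tau_sh_n)\to0\quad\text{for every }s\in\RR\times V.
\end{equation}

Let $\bar g$ be the average of $g$ over translations in $\theta$ by the
closure of the image of $V$ in $\TT^r$. By \eqref{alls}, uniform
continuity of $a$, and dominated convergence,
$\bar g(\tau_{(s_0,0)}h_n)\to0$ for each $s_0$. Now $\bar g(f)$ is the
sum of the values of $g$ on the components of $f$ in the cosets of
$\Lambda_0$, and $\Omega(v,v)$ is constant on each coset. Therefore
$\bar g(e^{-is_0\Delta_Y}h_n)\to0$. The $h_n$ involve a fixed finite set
of eigenvalues of $\Delta_Y$. On this set, each spectral projection is a
finite linear combination of the operators $e^{-is_0\Delta_Y}$. It
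follows that, for some eigenspace $\mathcal E$ of $\Delta_Y$, the form
$g$ takes arbitrarily small values on unit vectors
$f:\TT^r\to\mathcal E$ with frequencies in a single coset of $\Lambda_0$.

For such $f$, the modulus $|f|$ is invariant under $\Lambda_0^\perp$, and
$|w_f(t,y,\theta)|=|f(y,\theta-t\beta)|$. Thus
$g(f)=\iint\tilde a|f|^2$, where
$$\tilde a(y,\theta)=\int_0^T\!\!\int_{\Lambda_0^\perp}
a(y,\Phi_{\theta+t\beta+\vartheta}\rho)\,d\vartheta\,dt.$$
By compactness there are $\theta_0$ and a unit vector
$\varphi\in\mathcal E$ with
$\int_Y\tilde a(y,\theta_0)|\varphi|^2dy=0$. Since $Y$ is connected,
elliptic unique continuation shows that $\varphi$ is nonzero on a dense
set. So $\tilde a(\cdot,\theta_0)=0$, and the result follows because $a$
is continuous and nonnegative.
\end{proof}

\section{Observability in Integrable Systems}\label{sec:main}

We return to the notation of Section~\ref{sec:actions} for the whole of
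$X$.

\begin{theorem}\label{thm:main}
Let $X$ be a finite product of globally integrable manifolds, let
$0\leq a\in C(X)$, and let $T>0$. Then $a$ observes in time $T$ if and
only if, for every secondary ray $\mathcal T$, the weight $a$ is positive
at some point of $\bigcup_{0\leq t\leq T}\mathcal T(t)$.
\end{theorem}

\begin{remark}\label{rem:micro}
Suppose $m=1$, and let $G=\int_0^Te^{itF(I)}Ae^{-itF(I)}dt$, where
$0\leq A\in\A$ and $F$ is any real classical symbol of order two. Call a
weakly null sequence of unit vectors \emph{invisible} if
$\ang{Gu_n,u_n}\to0$. Such a sequence exists exactly when $J=\{1\}$ is
unobserved. In that case $Y$ is a point, and all our arguments apply
unchanged with $\sigma(A)$ in place of $a$. So an invisible sequence
exists if and only if $\sigma(A)$ vanishes on some secondary ray for
$0\leq t\leq T$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
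Suppose that $a$ vanishes on a secondary ray for $0\leq t\leq T$. The
ray gives a profile with $J=\{1,\dots,m\}$ and $q(v)=\beta\cdot v$. As
at the end of the last proof, $g(f)=\int\tilde a|f|^2$ for
$f\in L^2(\TT^r/\Lambda^\perp)$, where $\tilde a$ is continuous and
$\tilde a(0)=0$. The profile is therefore dark, and \eqref{obs} fails by
Lemma~\ref{lem:real}.

Conversely, suppose that \eqref{obs} fails, and apply
Proposition~\ref{prop:hess}. On $\Lambda_0$ we have $q(v)=\beta\cdot v$.
So $(\Phi_{\theta_0}\rho,\Lambda_0,\beta)$ defines a secondary ray
$\mathcal T$ of $X_J$, and $a$ vanishes on $Y\times\mathcal T(t)$ for
$0\leq t\leq T$. By \eqref{exist}, the product of $\mathcal T$ with any
orbit of the torus action belonging to $Y$ is a secondary ray of $X$.
The weight vanishes on it for $0\leq t\leq T$.
\end{proof}

For a single factor, the secondary rays can be located using only the
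classical flow. A \emph{nondispersive torus}\footnote{The set may be a
finite union of tori. Each component is then nondispersive as well, as
one sees by saturating $\Lambda$ in $\Gamma_\rho$.} is a set
$\{\Phi_\vartheta\rho:\vartheta\in\Lambda^\perp\}$, where the subgroup
$\Lambda\subset\Gamma_\rho$ satisfies \eqref{null} with
$\varpi=\varpi_\rho$ and $\Omega=\Omega_\rho$.

\begin{corollary}\label{cor:classical}
Let $X$ be globally integrable. If $a$ is positive somewhere on every
nondispersive torus, then it observes in every time. If $a$ vanishes in
a neighborhood of one, then it does not observe in small time.

In particular, a closed set meets the projection of every nondispersive
torus if and only if \eqref{obs} holds for every $T>0$ with $a$ the
indicator function of any of its open neighborhoods.
\end{corollary}

\begin{proof}
It suffices to show that the nondispersive tori are exactly the initial
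sets $\mathcal T(0)$ of secondary rays. For a secondary ray, $\Lambda$
is isotropic and $F'(k_j)\cdot v$ is bounded for $v\in\Lambda$. Since
$F'(k_j)=|k_j|(\varpi_\rho+o(1))$, we get \eqref{null}. Conversely,
assume \eqref{null} and take the sequence in \eqref{exist}. Then
$F'(k_j)-j\varpi_\rho$ is bounded, so along a subsequence it converges to
some $\beta$. Property \eqref{taylor} now gives
Definition~\ref{def:ray}.
\end{proof}

On surfaces we can dispense with global actions. Let $X$ be a closed
connected surface, and let $Q$ be a self-adjoint classical operator of
order one commuting with $\Delta$. Let $p$ be its principal symbol,
restricted to the unit cosphere bundle. A \emph{leaf} is a connected
component of a level set of $p$. It is \emph{regular} if $dp\neq0$ on
it, and is then a Liouville torus; otherwise it is \emph{singular}. A
regular leaf is \emph{twistless} if the rotation number, as a function of
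$p$, has zero derivative there. We assume:
\begin{equation}\label{S}
\begin{minipage}{0.85\textwidth}
Each level set of $p$ has finitely many leaves. For each singular leaf
$\leaf$ there is a closed geodesic $\gamma_\leaf$ such that every
trajectory in $\leaf$ tends, as $t\to+\infty$, to one of its two oriented
lifts.
\end{minipage}
\end{equation}

\begin{theorem}\label{thm:surfaces}
Assume \eqref{S}, and consider the following sets: the geodesics
$\gamma_\leaf$; the projections of the regular leaves; and the closed
geodesics that lift to twistless leaves. If $a$ is positive somewhere on
each of them, then it observes in every time. If $a$ vanishes on a set
of the first or second kind, then it observes in no time. If $a$
vanishes near a set of the third kind, then it does not observe in small
time.
\end{theorem}

\begin{remark}
Condition \eqref{S} holds for surfaces of revolution and Liouville tori
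whose profile functions have nondegenerate critical points with distinct
critical values. It also holds for the triaxial ellipsoid, where the
$\gamma_\leaf$ are the three principal ellipses. See \cite{TZ,Toth} for
these systems. Concentration of eigenfunctions on an unstable
$\gamma_\leaf$ goes back to Colin de Verdi\`ere and Parisse \cite{CP}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
We may assume $a\neq0$. Write $G=G_T$. We first show that \eqref{obs}
fails only if there is an invisible sequence, by the
compactness--uniqueness argument of \cite{BLR}. If there is none, then
$0$ is not in the essential spectrum of $G_T$, nor in that of $G_{T'}$
for some $T'<T$. Suppose $0\neq u\in\ker G_T$. The vectors
$e^{-is\Delta}u$ with $0\leq s\leq T-T'$ lie in the finite dimensional
space $\ker G_{T'}$. By holomorphy in $\operatorname{Im}s<0$, so do
those for all real $s$. Then $\ker G_{T'}$ contains an eigenfunction,
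contrary to unique continuation. Thus $G_T$ is invertible.

Next we localize to a leaf $\leaf$. Let $B_0$ have order zero and be
microlocally $1$ near $\leaf$ and $0$ near the other leaves of the same
level. Let $\chi$ be a smooth cutoff equal to $1$ near that level, with
small support. Then $B=B_0\chi(Q(1+\Delta)^{-1/2})$ is microlocally $1$
near $\leaf$, has microsupport as close to $\leaf$ as we wish, and
commutes with $\Delta$ modulo smoothing operators. It therefore commutes
with $e^{-it\Delta}$ and with $G$ modulo compact operators. If $u_n$ is
invisible, then $Gu_n\to0$, and so $GBu_n\to0$. Choosing $\leaf$ to meet
the support of a defect measure of $u_n$ and taking a diagonal sequence,
we obtain an invisible sequence concentrated on $\leaf$. The same
operators show that concentration on $\leaf$ is preserved by
$e^{-it\Delta}$. So it suffices to decide which leaves carry invisible
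sequences.

Let $\leaf$ be singular, and let $u_n$ be any weakly null sequence of
unit vectors concentrated on it. A defect measure of $e^{-it\Delta}u_n$,
averaged over $[0,T]$, is supported on $\leaf$. It is invariant under
the geodesic flow, as one sees by testing with $[\Delta,B']$ for $B'$ of
order $-1$. By \eqref{S} it is carried by the lifts of $\gamma_\leaf$.
Hence $u_n$ is invisible exactly when $a$ vanishes on $\gamma_\leaf$.

Let $\leaf$ be regular. We use the quantum action-angle normal form
\cite{CdV2}. There are a Fourier integral operator
$U:L^2(X)\to L^2(\TT^2)$, microlocally unitary near $\leaf$, and a real
classical symbol $F$ of order two, such that $U\Delta=F(D)U$ microlocally
near $\leaf$.\footnote{Quantize homogeneous action-angle coordinates.
Then $\sqrt\Delta$ and $Q$ have principal symbols $p_1(\xi),p_2(\xi)$
with independent differentials. If $b_1,b_2$ are the next terms that
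depend on the angles, commutation gives $H_{p_1}b_2=H_{p_2}b_1$. So $b_j$
differs from its angular mean by $H_{p_j}b$ for a single symbol $b$, and
a further unitary conjugation removes the difference. One iterates and
sums asymptotically.} The leaf corresponds to an orbit
$\leaf'\subset S^*\TT^2$ of the translations. For sequences concentrated
on $\leaf$, Duhamel's formula gives
$Ue^{-it\Delta}u_n-e^{-itF(D)}Uu_n\to0$. Choose $A\geq0$ on $\TT^2$
whose symbol is the transported weight on $\leaf'$ and is positive
elsewhere. Since $e^{-itF(D)}$ preserves frequencies, invisible
sequences for $A$ concentrate on $\leaf'$. They correspond under $U$ to
invisible sequences concentrated on $\leaf$.

Now apply Remark~\ref{rem:micro} with $I=D$. By the proof of
Corollary~\ref{cor:classical}, the secondary rays in $\leaf'$ start
exactly at its nondispersive tori. One of these is $\leaf'$ itself. A
nonzero $\Lambda$ satisfies \eqref{null} precisely when it is tangent to
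the level curve of $F_2$ at a point of zero curvature. This means that
the trajectories are closed and the leaf is twistless, and the
corresponding tori are the closed trajectories.
\end{proof}

\section{Consequences for Spheroids, Berger Spheres and Products}

By a \emph{spheroid} we mean the surface $x_1^2+x_2^2+x_3^2/b^2=1$ with
$0<b\neq1$. It is prolate if $b>1$. On the unit sphere
$S^3\subset\mathbb C^2$, let $\Delta_0$ be the round Laplacian, let
$I_1=(\Delta_0+1)^{1/2}$, and let $I_2$ be the self-adjoint generator of
the Hopf action $x\mapsto e^{i\phi}x$. For $0\neq\kappa<1$, the
\emph{Berger sphere} $S^3_\kappa$ has Laplacian
$\Delta_0-\kappa I_2^2$. It is globally integrable, with
$F(k)=k_1^2-1-\kappa k_2^2$.

\begin{corollary}\label{cor:examples}
For every $T>0$ the following hold.
\begin{enumerate}
\item A weight on a spheroid observes in time $T$ if and only if it is
positive somewhere on the equator.
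\item A weight on a Berger sphere observes in time $T$ if and only if it
is positive somewhere on every Hopf fiber.
\item Let each $X_i$ be a Zoll manifold, a flat torus or a prolate
spheroid. A weight on $X_1\times\dots\times X_m$ observes in time $T$ if
and only if it is positive somewhere on every set
$C_1\times\dots\times C_m$, where $C_i$ is, respectively, a closed
geodesic, the whole torus, or the equator. In particular a product of
observing weights observes.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case the listed sets are projections of orbits, and the
projection of every orbit contains one of them. By
Theorem~\ref{thm:main} and Remark~\ref{rem:ray}, it is enough to show
that all secondary rays have $\Lambda=0$. This is so if every
$\Omega_\rho$ is positive definite. It is also so if $m=1$, $r=2$ and
every $\Omega_\rho$ is invertible. Indeed, Euler's identity gives
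$\varpi=\Omega\iota$ and $\Omega(\iota,\iota)>0$, so a vector $v$
satisfying \eqref{null} would lie in the kernel of $\Omega$. This
settles the Berger spheres. The Hessians of Zoll manifolds and flat tori
are positive definite, so only that of a spheroid remains to be computed.

Let $\varrho$ be the distance to the axis and $ds$ arclength on a
meridian. In action space the curve $F_2=1$ is $c\mapsto(c,\Theta(c))$,
$|c|\leq1$, where \cite[\S1.3]{Zelditch}
$$\Theta(c)=|c|+\frac1\pi\int(1-c^2/\varrho^2)_+^{1/2}\,ds.$$
Put $e=b^2-1$ and $z=(1+e\varrho^2)^{1/2}$, and substitute
$\varrho^2=\cos^2\phi+c^2\sin^2\phi$ with $|\phi|\leq\pi/2$. This gives
$$\Theta-c\Theta'=\frac1\pi\int z\,d\phi>0,\qquad
\Theta'=-\frac e\pi\int\frac{c\,d\phi}{1+z},$$
and hence
$$\Theta''=-\frac e\pi\int\frac{z+1+e\cos^2\phi}{z(1+z)^2}\,d\phi.$$
Since $e>-1$, the last integrand is positive for $|c|\leq1$. In the
basis $(c,\Theta)$, $(1,\Theta')$, the form $\Omega$ is diagonal with
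entries $2$ and $-2\Theta''/(\Theta-c\Theta')$. It is therefore
invertible for $b\neq1$ and positive definite for $b>1$.
\end{proof}

When the Hessian is indefinite, the dispersion of one factor can cancel
that of another. Let $S^1_R$ be the circle of radius $R$.

\begin{corollary}\label{cor:product}
Let $X=S^3_\kappa\times S^1_R$ with $0<\kappa<1$.
\begin{enumerate}
\item Suppose that $v_1^2-\kappa v_2^2+R^{-2}v_3^2=0$ has no nonzero
integer solution. Then $a$ observes in a given time $T>0$ if and only if
it is positive somewhere on every product of a Hopf fiber with $S^1_R$.
In particular a product of observing weights observes.
\item If $R^{-2}=\kappa$, then there are weights $a_1$ on $S^3_\kappa$
and $a_2$ on $S^1_R$, each satisfying the geometric control condition,
such that $a_1\otimes a_2$ observes in no time.
\end{enumerate}
\end{corollary}

\begin{remark}
Take $\kappa=1/3$. For $R=1$ the first case applies, since the exponent
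of $3$ in a nonzero sum of two squares is even. For $R=\sqrt3$ the
second case applies.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
In the first case $\Omega$ has no nonzero isotropic lattice, and we argue
as before.

In the second case the invisible waves can be written down. We use the
map $(x,\phi)\mapsto e^{i\phi}x$ from $X$ onto the round sphere, which is
an instance of Cheeger's deformation \cite{Cheeger}. The Berger metric
does not have constant curvature. By Beltrami's theorem, some great
circle $\gamma$ is therefore not the image of a Berger geodesic. By
compactness, for small $\delta>0$ the closed round $\delta$-neighborhood
of $\gamma$ contains no complete Berger geodesic. Let $a_1$ vanish
exactly on this neighborhood, and let $a_2\neq0$ be supported in the arc
of angles $|\phi|\leq\delta/2$. Both weights satisfy the geometric
control condition.

Let $\mathbf e,\mathbf e'$ be an orthonormal basis of the real plane of
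$\gamma$. Set $h_l(x)=(x\cdot\mathbf e+i\,x\cdot\mathbf e')^l$, a
spherical harmonic of degree $l$, and $u_l(x,\phi)=h_l(e^{i\phi}x)$.
Then $D_\phi u_l=I_2u_l$, so
$$\Delta u_l=(\Delta_0-\kappa I_2^2+\kappa D_\phi^2)u_l=l(l+2)u_l.$$
On the support of $a_1\otimes a_2$, the point $e^{i\phi}x$ is at distance
at least $\delta/2$ from $\gamma$, so $|u_l|\leq\cos^l(\delta/2)$ there.
On the other hand $\|u_l\|^2$ is a constant multiple of $(l+1)^{-1}$.
Thus \eqref{obs} fails for every $T$.
\end{proof}

\end{document}
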